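\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{problem}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The geography of surfaces of general type outside nine lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The classification of minimal complex surfaces of general type starts from
two positive integers, $K^2$ and $\chi=\chi(\hol_S)$, which are equivalent
to the two Chern numbers. They are subject to the inequalities of Noether
and of Bogomolov--Miyaoka--Yau,
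$$ 2\chi-6\ \leq\ K^2\ \leq\ 9\chi $$
(cf. \cite{BHPV}, Chapter VII). Let us call {\em admissible} a pair of
positive integers which satisfies both. No further restriction is known,
and the following question is called the geography problem.

\begin{problem}\label{geo}
Which admissible pairs $(\chi,K^2)$ are the invariants of a minimal surface
of general type?
\end{problem}

The difficulty depends on the sign of the index $\sigma:=K^2-8\chi$. Using
fibrations of genus $2$, Persson (\cite{persson}) realized all admissible
pairs with $\sigma\leq 0$ outside a few lines, and these lines were then
filled by Xiao (\cite{xiao}).

Surfaces of positive index are much harder to find. Sommese
(\cite{sommese}) took base changes of a fibration on one of Hirzebruch's
ball quotients (\cite{hirz}), and proved in this way that the ratios
$K^2/\chi$ are dense in $[8,9]$. Roulleau and Urz\'ua (\cite{RU}) proved
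the same density for simply connected surfaces. As for individual pairs,
the \'etale covers of the surface of Cartwright and Steger (\cite{CS}) fill
the line $K^2=9\chi$, and Z. Chen (cf. \cite{chen1}, \cite{chen2}) realized
the admissible pairs with $K^2\leq 9\chi-C$, for an explicit constant $C$
larger than one hundred. We are not aware of a later improvement.

We prove the following

\medskip
{\bf Main Theorem.} {\em For all integers $x,y$ with
$$ 8x\ <\ y\ \leq\ 9x-10 $$
there is a minimal smooth complex surface $S$ of general type with
$\chi(\hol_S)=x$ and $K_S^2=y$. One can choose $S$ with a fibration of genus
$4$ over an irrational curve.}
\medskip

Together with the results just quoted, this answers Problem \ref{geo}
everywhere except on the nine lines $K^2=9\chi-\delta$, $1\leq\delta\leq 9$.
We do not settle these lines. On five of them we obtain certain residue
classes of $\chi$ modulo $5$ (Corollary \ref{rest}).

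The fibres of our surfaces are the curves $y^5=x^3-3px+2q$. Catanese and
Dettweiler (\cite{CD}) showed that these curves sweep out ball quotients
with $K^2=45$, which are \'etale quotients of Hirzebruch's surface (cf. also
\cite{ishida}). Base changes of such a fibration, in the manner of Sommese,
only give surfaces whose index is divisible by $5$ and whose {\em defect}
$\delta:=9\chi-K^2$ is divisible by $3$. The task is to reach the other
fourteen classes of $(\sigma \bmod 5,\ \delta\bmod 3)$ while keeping
$\delta$ small.

For this purpose we treat the above equation like the Weierstrass equation
of an elliptic surface, and we admit six kinds of fibres which are not
semistable. Their contributions to the invariants are found by comparison
with the stable reduction, a standard method (cf. \cite{tan}).

In section $2$ we attach a surface to a suitable rational function $J$ on a
curve, and in section $3$ we compute its invariants from the ramification
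of $J$. Section $4$ produces the functions $J$ from triangulations, and in
section $5$ we list fifteen triangulations which prove the theorem. All
computations can be checked by hand.

\section{Cyclic covers of degree five}

Let $B$ be a smooth projective curve of genus $b\geq 1$, and let
$J:B\to\PP^1$ be a morphism of degree $d>0$. Assume that

\begin{itemize}
\item[1)] every zero of $J$ has order $3$;
\item[2)] every zero of $J-1$ has order $1$ or $2$;
\item[3)] every pole of $J$ has order $1,2,3,4,6$ or $10$.
\end{itemize}

A pole of order $n$ will be called a {\em special point of type $n$}, and a
simple zero of $J-1$ a {\em special point of type $Q$}. To the special
points we attach the following numbers:
$$
\begin{array}{|c|ccccccc|}
\hline
\text{type} & 1&2&3&4&6&10&Q\\
\hline
t & 0&1&3&0&3&0&\\
\nu & 1&8&21&4&24&10&15\\
\hline
\end{array}
$$
Thus $\nu=n+6t$ for a point of type $n$. Sums over $P$ will always be taken
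over the special points.

\begin{definition}
The function $J$ is {\em good} if it satisfies 1), 2), 3) and if
$\sum_P\nu_P=30\ell$ for an integer $\ell$. We denote by $r$ the degree of
the part of the ramification divisor of $J$ lying over
$\PP^1\setminus\{0,1,\infty\}$.
\end{definition}

\begin{lemma}\label{weier}
If $J$ is good, there are a line bundle $L$ of degree $\ell$ on $B$ and
sections $p\in H^0(L^{10})$, $q\in H^0(L^{15})$ such that
$\Delta:=p^3-q^2$ has divisor $\sum_P\nu_PP$, and such that
$(\ord p,\ord q)$ equals $(2t,3t)$ at a pole of $J$ and $(5,8)$ at a point
of type $Q$.
\end{lemma}

\begin{proof}
Write $\dv(J)=3D_0-D_\infty$ and $\dv(J-1)=2D_1+D_Q-D_\infty$, where $D_Q$
is the sum of the points of type $Q$. Let $T=\sum t_PP$, summed over the
poles, and set
$$ A_p:=D_0+2T+5D_Q,\qquad A_q:=D_1+3T+8D_Q. $$
Then $3A_p-2A_q=\dv(J/(J-1))$. Hence $M:=A_q-A_p$ satisfies the linear
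equivalences $2M\sim A_p$ and $3M\sim A_q$. Moreover
$$ 3A_p-\dv(J)=D_\infty+6T+15D_Q=\sum_P\nu_PP, $$
so that $\deg M=5\ell$. Since $\mathrm{Pic}^0(B)$ is divisible, there is an
$L$ with $L^5\cong\hol_B(M)$. Choose $p,q$ with divisors $A_p,A_q$, scaled
so that $p^3/q^2=J/(J-1)$. Then $\Delta=p^3/J$ has the required divisor.
\end{proof}

Let $x,y$ be the tautological coordinates on the total space of
$L^5\oplus L^3$, and consider the surface
\begin{equation}\label{eq}
y^5=x^3-3px+2q .
\end{equation}
We denote by $f:S\to B$ its relatively minimal smooth projective model, and
call $S$ a surface {\em attached to $J$}. Since $b\geq1$, every rational
curve on $S$ lies in a fibre. Therefore $S$ is minimal.

We close up the fibres of (\ref{eq}) in the weighted plane $\PP(1,3,5)$.
This adds to each fibre one point at infinity, where the family is smooth
and where $x,y$ have poles of orders $5,3$. Over $\{\Delta\neq0\}$ we obtain
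smooth curves of genus $4$, on which
$$
\omega_1=\frac{dx}{y^2},\quad \omega_2=\frac{x\,dx}{y^4},\quad
\omega_3=\frac{dx}{y^3},\quad \omega_4=\frac{dx}{y^4}
$$
are a basis of the holomorphic differentials. These forms have weights
$-1,-2,-4,-7$, so over $\{\Delta\ne0\}$ they identify $f_*\omega_{S/B}$ with
$$ \mathcal V:=L\oplus L^2\oplus L^4\oplus L^7 . $$

\section{The singular fibres}

For a special point $P$ let $\varepsilon_P:=e(f^{-1}(P))+6$, where $e$ is
the topological Euler number.

\begin{prop}\label{local}
The sheaf $f_*\omega_{S/B}$ is a subsheaf of $\mathcal V$. Its colength
$\lambda_P$ at a special point $P$ and the number $\varepsilon_P$ are as
follows:
$$
\begin{array}{|c|ccccccc|}
\hline
\text{\rm type} & 1&2&3&4&6&10&Q\\
\hline
\lambda & 0&3&8&1&10&4&6\\
\varepsilon & 4&6&13&6&8&1&6\\
\hline
\end{array}
$$
\end{prop}

\begin{proof}
We work over a small disc around $P$, with coordinate $s$. In the first
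three steps $P$ is a pole of order $n$.

\smallskip
{\em Step 1: the stable reduction.} By Lemma \ref{weier}, if we substitute
$s^t\xi$ for $x$ in the cubic and divide by $s^{3t}$, we get for $s=0$ a
polynomial with a double root and a simple root. So, after a translation
$x\mapsto x+h(s)$, the equation becomes
$$ y^5=(x-s^tu)(x^2-s^{2t+n}v), $$
where $u(s),v(s)$ are units. The translation does not change the module
generated by $\omega_1,\dots,\omega_4$. Put $s=\tau^{10}$ and
$$
(x_1,y_1):=(s^{-t}x,\ s^{-3t/5}y),\qquad
(x_2,y_2):=(s^{-n/2}x_1,\ s^{-n/5}y_1).
$$
In these coordinates the equation reads, respectively,
$$
y_1^5=(x_1-u)(x_1^2-s^nv),\qquad y_2^5=(s^{n/2}x_2-u)(x_2^2-v).
$$
Take the projective family given by the first equation, and let $W$ be its
weighted blow up at the origin, with weights $(5n,2n,1)$ for
$(x_1,y_1,\tau)$. The central fibre of $W$ is $C_1+C_2$, where $C_i$ is the
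smooth model, of genus $2$, of the $i$-th equation at $s=0$. The point
$x_1=0$ of $C_1$ is attached to the point at infinity of $C_2$. At this node
$W$ has the equation
$$ z_1z_2=\tau^n,\qquad z_1:=x_1/y_1^2,\quad z_2:=y_2^2/x_2, $$
and elsewhere $W$ is smooth over the disc. The group $\mu_{10}$ acts on $W$
by $\tau\mapsto\zeta\tau$, leaving $x$ and $y$ invariant. Over the
$s$-disc, $S$ is the relatively minimal model of $W/\mu_{10}$.

\smallskip
{\em Step 2: the number $\lambda$.} Consider the relative forms
$$
\eta_1=\frac{dx_1}{y_1^2}=s^{n/10}\frac{dx_2}{y_2^2},\qquad
\eta_2=\frac{x_1dx_1}{y_1^4}=s^{n/5}\frac{x_2dx_2}{y_2^4},
$$
$$
\eta_3=\frac{dx_2}{y_2^3}=s^{n/10}\frac{dx_1}{y_1^3},\qquad
\eta_4=\frac{dx_2}{y_2^4}=s^{3n/10}\frac{dx_1}{y_1^4}.
$$
The first two restrict to a basis of $H^0(K_{C_1})$ and vanish on $C_2$. The
last two restrict to a basis of $H^0(K_{C_2})$ and vanish on $C_1$. Hence the
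$\eta_i\wedge d\tau$ are a basis of the direct image of the canonical sheaf
of $W$. We have $\eta_i=s^{\gamma_i}\omega_i$, with
$$
(\gamma_1,\dots,\gamma_4)=
\Big(\frac t5,\ \frac{2t}5,\ \frac{8t+n}{10},\ \frac{14t+3n}{10}\Big).
$$
Since $W$ has at most a rational double point, a $2$-form
$\sum h_i(s)\,\omega_i\wedge ds$ is holomorphic on $S$ if and only if its
pull back $10\sum h_is^{-\gamma_i}\tau^9\eta_i\wedge d\tau$ is regular on
$W$. This means that $\ord h_i\geq\gamma_i-\frac9{10}$, that is,
$\ord h_i\geq\lfloor\gamma_i\rfloor$, for all $i$. So
$\lambda=\sum_i\lfloor\gamma_i\rfloor$, which gives the values in the table.

\smallskip
{\em Step 3: the number $\varepsilon$.} For $n=1$ the surface
$y^5=(x-u)(x^2-sv)$ is smooth. Its central fibre is irreducible and
homeomorphic to $C_1$, so $\varepsilon=4$. For $n=10$ the quotient
$W/\mu_{10}$ is smooth with central fibre $C_1+C_2$, so $\varepsilon=1$.

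Let $n\in\{2,3,4,6\}$. The action of $\mu_{10}$ on the two components is
$$
(x_1,y_1)\mapsto(x_1,\zeta^{-6t}y_1),\qquad
(x_2,y_2)\mapsto(\zeta^{-5n}x_2,\zeta^{-6t-2n}y_2).
$$
Let $\Gamma_i$ be the image of $C_i$ in the quotient. Its multiplicity in
the fibre is the order of the group which acts effectively on $C_i$. It has
genus $2$ if this group is trivial, and is rational otherwise.

At a fixed point of $\mu_{10}$ the quotient is toric. Indeed, with
$w=x/y^2$ we have at the node
$$
z_1=ws^{-\alpha},\quad z_2=w^{-1}s^{\beta},\qquad
\alpha=-\frac t5,\quad \beta=\frac{n-2t}{10}.
$$
The invariant monomials in $\tau,w$ are the monomials in $s,w$. Hence the
quotient is given by the cone of slopes $\ord w/\ord s\in[\alpha,\beta]$. It
is resolved by a sequence of fractions from $\alpha$ to $\beta$ in which
consecutive terms are Farey neighbours (cf. \cite{fulton}, section 2.6).
The inner terms give a chain of rational curves, whose multiplicities in the
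fibre are the denominators.

The same rule applies, with $\beta=\infty=1/0$, at a fixed point with local
coordinates $\tau$ and $ws^{-\alpha}$, where $w$ is invariant. We call the
resulting chain a {\em tail}. The relevant points are:

\begin{itemize}
\item if $t\ne0$, the point at infinity of $C_1$ ($w=x/y^2$, $\alpha=-t/5$)
and the point $x_1=u$ of $C_1$ ($w=y$, $\alpha=3t/5$);
\item if $n=4$, the two points $y_2=0$ of $C_2$ ($w=y$, $\alpha=4/5$).
\end{itemize}

For $n=3$ there are two more singular points. The two points $y_2=0$ form
one orbit, and their stabilizer $\mu_5$ acts by scalars on $(\tau,y_2)$.
This gives a tail consisting of one curve of multiplicity $2$. The five
points $x_2=0$ form one orbit, and their stabilizer $\mu_2$ acts by scalars
on $(\tau,x_2)$. This gives a tail consisting of one curve of multiplicity
$5$. At all other points the stabilizer acts by reflections.

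The sequences at the node are
$$
\begin{array}{ll}
n=2:\ \ -\frac15,\,0; & n=3:\ \ -\frac35,\,-\frac12,\,-\frac13,\,-\frac3{10};\\[4pt]
n=4:\ \ 0,\,\frac13,\,\frac25;\qquad & n=6:\ \ -\frac35,\,-\frac12,\,0.
\end{array}
$$
Those of the tails at fixed points are, omitting the last term $\infty$,
$$
\textstyle
(-\frac15,0),\ (\frac35,\frac23,1)\ \text{ if } t=1;\quad
(-\frac35,-\frac12,0),\ (\frac95,2)\ \text{ if } t=3;\quad
(\frac45,1)\ \text{ if } n=4.
$$
The fibre of the resolved quotient is therefore a normal crossing tree with
the following multiplicities. Tails are read starting from $\Gamma_i$, and
the component of genus $2$ is in boldface.
$$
\begin{array}{|c|c|c|c|c|c|c|}
\hline
n&\text{tails on }\Gamma_1&\Gamma_1&\text{chain}&\Gamma_2&
\text{tails on }\Gamma_2&e\\
\hline
2&(1),\ (3,1)&5&&\mathbf 1&&2\\
3&(2,1),\ (1)&5&2,\,3&10&(2),\ (5)&10\\
4&&\mathbf 1&3&5&(1),\ (1)&2\\
6&(2,1),\ (1)&5&2&\mathbf 1&&3\\
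\hline
\end{array}
$$
A component of multiplicity $m$ has self intersection $-m'/m$, where $m'$ is
the sum of the multiplicities of its neighbours. We can thus contract
successively the following $(-1)$-curves.

\begin{itemize}
\item $n=2$: $\Gamma_1$ and the curve of multiplicity $3$. The remaining
rational curves have self intersections $-2,-3$.
\item $n=3$: $\Gamma_1$, $\Gamma_2$ and the tail of multiplicity $5$. There
remain $-2,-2,-2,-3,-3,-4$.
\item $n=4$: $\Gamma_2$ and the curve of multiplicity $3$. There remain
$-3,-3$.
\item $n=6$: $\Gamma_1$. There remain $-2,-2,-2,-4$.
\end{itemize}

The resulting fibres are relatively minimal, with Euler numbers $0,7,0,2$.
Hence $\varepsilon=6,13,6,8$.

\smallskip
{\em Step 4: type $Q$.} Here $p=s^5u$ and $q=s^8v$ with units $u,v$. Putting
$s=\tau^2$, $x=\tau^5x_1$ and $y=\tau^3y_1$, we get the smooth family
$$ y_1^5=x_1^3-3ux_1+2\tau v . $$
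The involution $(\tau,x_1,y_1)\mapsto(-\tau,-x_1,-y_1)$ has two fixed
points, the origin and the point at infinity of the central fibre. So the
fibre of $S$ consists of a double curve of genus $2$ and two disjoint
$(-2)$-curves, each meeting it once, and $\varepsilon=6$. The argument of
Step 2, applied to the forms $\omega_i$ written in $x_1,y_1$, gives
$(\gamma_i)=(\frac12,1,2,\frac72)$ and $\lambda=6$.
\end{proof}

\begin{prop}\label{inv}
Let $S$ be attached to a good function $J$. Then
$$
\sigma(S)=5\ell-\sum_Pa_P,\qquad \delta(S)=\frac{3r}2+\sum_P\delta_P,
$$
where $a_P$ and $\delta_P$ are given by
$$
\begin{array}{|c|ccccccc|}
\hline
\text{\rm type} & 1&2&3&4&6&10&Q\\
\hline
10\,a_P & 23&44&93&32&72&0&45\\
20\,\delta_P & 27&56&137&58&88&0&45\\
\hline
\end{array}
$$
\end{prop}

\begin{proof}
The usual formulae for a fibration of genus $4$ (\cite{BHPV}, Chapter III)
give
$$
\chi=3(b-1)+14\ell-\sum_P\lambda_P,\qquad
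e(S)=12(b-1)+\sum_P\varepsilon_P .
$$
By Noether's formula, $\sigma=4\chi-e(S)$ and $\delta=e(S)-3\chi$. Using
$30\ell=\sum\nu_P$ we get
$$
\sigma=5\ell-\sum_P\Big(4\lambda_P+\varepsilon_P-\frac{17}{10}\nu_P\Big),
$$
$$
\delta=3(b-1)+\sum_P\Big(3\lambda_P+\varepsilon_P-\frac75\nu_P\Big).
$$
Let $N_\infty$ be the number of poles of $J$, and $N_Q$ the number of points
of type $Q$. Hurwitz' formula reads
$$
2b-2=-2d+\frac{2d}3+\frac{d-N_Q}2+(d-N_\infty)+r .
$$
Since $d$ is the sum of the orders of the poles, it follows that
$3(b-1)=\frac{3r}2+\sum_Ph_P$, where $h_P=\frac n4-\frac32$ for type $n$ and
$h_P=-\frac34$ for type $Q$. It only remains to insert the values of
Proposition \ref{local}.
\end{proof}

\begin{rem}
The points of type $10$ contribute nothing to the defect. We therefore need
functions $J$ of large degree almost all of whose poles have order $10$.
\end{rem}

\section{The construction of the base curves}

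Coverings with prescribed branching are classically obtained from
tessellations (cf. \cite{EEK}). By a {\em triangulation} we mean a connected
closed surface made of finitely many oriented triangles, whose sides are
glued by orientation reversing maps. Loops and multiple edges are allowed. A
side may also be {\em folded}, that is, glued to itself by the reflection in
its midpoint. The {\em degree} of a vertex is the number of corners at it.

On the set of all sides of all triangles, let $g_0$ be the permutation which
rotates each triangle, and let $g_1$ be the gluing involution. The cycles of
$g_\infty:=(g_0g_1)^{-1}$ correspond to the vertices, and their lengths are
the degrees. By Riemann's existence theorem the surface carries a complex
structure and a function $J$ with monodromies $g_0,g_1,g_\infty$ over
$0,1,\infty$, and with $r=0$. It satisfies 1) and 2). Its points of type $Q$
correspond to the folded sides, and its poles of order $n$ to the vertices
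of degree $n$.

\begin{lemma}\label{moves}
Let $J$ satisfy 1), 2), 3). Each of the following changes can be made
without otherwise altering the ramification over $0,1,\infty$:

\begin{itemize}
\item[a)] increase $r$ by $2$;
\item[b)] replace a pole of order $4$ and a pole of order $6$ by one pole of
order $10$, and increase $r$ by $1$.
\end{itemize}
In both cases the genus of $B$ increases by $1$.
\end{lemma}

\begin{proof}
For a), append to the monodromy tuple two copies of a transposition. For b),
let $\theta$ be a transposition which exchanges a letter of the $4$-cycle of
$g_\infty$ with a letter of the $6$-cycle. Replace the entry $g_\infty$ by
the two entries $g_\infty\theta$ and $\theta$, the latter over a new branch
point. In $g_\infty\theta$ the two cycles are joined. In both cases the new
tuple is transitive and has product $1$, and the genus follows from Hurwitz'
formula.
\end{proof}

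Cut a rectangle along a diagonal and glue two opposite sides. We obtain a
cylinder with vertices $U,V$, with triangles $UUV$ and $UVV$, with two edges
$UV$, and with a boundary loop at each vertex. Gluing $N\geq2$ such
cylinders in a cycle, we get a torus $T_N$ with $N$ vertices, all of degree
$6$.

We now modify a cylinder. An operation has {\em gain} $(i,j)$ if it raises
the degree of $U$ by $i$ and that of $V$ by $j$. The roles of $U$ and $V$
may always be exchanged. First, we may perform one of four {\em
subdivisions}.

\begin{itemize}
\item[$S_3$:] Join an interior point $O$ of $UUV$ to the three corners. The
new vertex has degree $3$, and the gain is $(2,1)$.
\item[$S_{34}$:] Perform $S_3$, then subdivide one triangle $UVO$ in the
same way. The new vertices have degrees $4,3$, and the gain is $(3,2)$.
\item[$S_4$:] Join an interior point of an edge $UV$ to the two opposite
corners. The new vertex has degree $4$, and the gain is $(1,1)$.
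\item[$S_{44}$:] Do this for two points of the same edge. The new vertices
have degrees $4,4$, and the gain is $(2,2)$.
\end{itemize}

In each case an edge $UV$ survives. We may then slit such an edge and fill
the slit with a piece bounded by two edges $UV$. These {\em insertions} can
be repeated at will. We use five pieces.

\begin{itemize}
\item[$I_Q$:] A triangle $UUV$ whose side $UU$ is folded. The gain is
$(2,1)$.
\item[$I_1$:] A triangle $UUV$ whose side $UU$ is glued to a second
triangle, the other two sides of which are glued to each other. The new
vertex has degree $1$, and the gain is $(4,1)$.
\item[$I_2$:] Two triangles $UVO$, glued along $OU$ and $OV$. The new vertex
has degree $2$, and the gain is $(2,2)$.
\item[$I_{11}$:] The piece $I_2$, with $I_1$ inserted in $OU$ and in $OV$,
both times with gain $4$ at $O$. The new vertices have degrees $10,1,1$, and
the gain is $(3,3)$.
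\item[$I_H$:] Apply $S_{44}$ to an edge of the torus with two triangles and
one vertex, obtaining degrees $10,4,4$. Slit this torus along the edge
joining the vertices of degree $4$, which become $U$ and $V$. The new vertex
has degree $10$, and the gain is $(4,4)$.
\end{itemize}

A piece of gain $(i,j)$ can also be inserted in the loop at a vertex, whose
degree then rises by $i+j$.

A {\em block} is a string of consecutive vertices of $T_N$, together with
operations on their loops and on the cylinders between them. We need the
blocks of the following table, in which a semicolon separates consecutive
cylinders. The name of a block lists its special points of type different
from $10$, and $N_{10}$ is its number of points of type $10$.

{\small
$$
\begin{array}{|l|c|l|c|}
\hline
\text{block}&\text{vertices}&\text{operations and gains}&N_{10}\\
\hline
{[6]}&1&\text{none}&0\\
{[2]}&1&I_2\text{ in the loop}&1\\
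{[\emptyset]}&2&I_H(4,4)&3\\
{[1Q]}&2&I_1(4,1),\text{ and }I_Q\text{ in the second loop}&2\\
{[114]}&2&S_4(1,1)+I_{11}(3,3)&3\\
{[244]}&2&S_{44}(2,2)+I_2(2,2)&2\\
{[34Q]}&2&S_{34}(3,2)+I_Q(1,2)&2\\
{[4QQ]}&2&S_4(1,1)+I_Q(2,1)+I_Q(1,2)&2\\
{[123]}&3&I_1(4,1);\ \ S_3(1,2)+I_2(2,2)&3\\
{[144Q]}&3&I_1(4,1);\ \ S_{44}(2,2)+I_Q(1,2)&3\\
{[QQQQ]}&3&I_Q(2,1)+I_Q(2,1);\ \ I_Q(1,2)+I_Q(1,2)&3\\
{[1111]}&4&I_1(4,1);\ \ I_{11}(3,3);\ \ I_1(1,4)&5\\
\hline
\end{array}
$$
}

In every block except $[6]$, each vertex of the string gains exactly $4$,
and so acquires degree $10$. Placing blocks one after the other around a
torus $T_N$, we obtain

\begin{prop}\label{blocks}
For every finite list of blocks with at least two vertices in total, there
is a function $J$ on a curve of genus $b\geq1$ which satisfies 1), 2), 3),
has $r=0$, and has exactly the special points of the given blocks. \qed
\end{prop}

\section{The Chern numbers}

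Consider the fifteen lists of blocks below. A star means that we apply Lemma
\ref{moves} b) once to the function given by Proposition \ref{blocks}. In
each case $\sum\nu_P=30\ell$ with the indicated integer $\ell$, so the
function is good. The last two columns are the index and the defect given by
Proposition \ref{inv}.

{\small
$$
\begin{array}{|l|l|c|c|c|r|r|}
\hline
\text{blocks}&\text{types}\neq10&N_{10}&r&\ell&\sigma_0&\delta_0\\
\hline
{[\emptyset]}&&3&0&1&5&0\\
{[114][6]}&1,1,4,6&3&0&2&-5&10\\
{[144Q][6]}^*&1,4,Q&4&1&2&0&8\\
\hline
{[4QQ][6]}^*&Q,Q&3&1&2&1&6\\
{[114][2][6]}^*&1,1,2&5&1&2&1&7\\
{[1Q][6]}&1,6,Q&2&0&2&-4&8\\
\hline
{[QQQQ]}&Q,Q,Q,Q&3&0&3&-3&9\\
{[1Q][1Q][2]}&1,1,2,Q,Q&5&0&3&-3&10\\
{[1111][2][2]}&1,1,1,1,2,2&7&0&3&-3&11\\
\hline
{[34Q]}&3,4,Q&2&0&2&-7&12\\
{[244][2][6]}^*&2,2,4&4&1&2&-2&10\\
{[1111][114]}&1,1,1,1,1,1,4&8&0&3&-2&11\\
\hline
{[1111][1Q]}&1,1,1,1,1,Q&7&0&3&-1&9\\
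{[2][2][6]}&2,2,6&2&0&2&-6&10\\
{[123]}&1,2,3&3&0&2&-6&11\\
\hline
\end{array}
$$
}

For instance, in the last row $\sum\nu_P=1+8+21+3\cdot10=60$, hence
$\ell=2$, $\sigma_0=10-(23+44+93)/10=-6$ and
$\delta_0=(27+56+137)/20=11$.

\begin{theo}\label{all}
Let $(\sigma_0,\delta_0)$ be one of these fifteen pairs, and let
$\sigma=\sigma_0+5i$, $\delta=\delta_0+3j$, with integers $i,j\geq0$. If
$\sigma>0$, there is a minimal surface of general type with
$$ \chi=\sigma+\delta,\qquad K^2=9\sigma+8\delta, $$
having a fibration of genus $4$ over an irrational curve.
\end{theo}

\begin{proof}
Add $i$ copies of the block $[\emptyset]$ to the list of the given row. Take
the function of Proposition \ref{blocks}, apply Lemma \ref{moves} b) if the
row has a star, and then apply Lemma \ref{moves} a) $j$ times.

Each copy of $[\emptyset]$ adds three points of type $10$, and so increases
$\ell$ by $1$. Each application of a) increases $r$ by $2$. The resulting
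function is good, and by Proposition \ref{inv} a surface $S$ attached to it
has index $\sigma$ and defect $\delta$. This is equivalent to the stated
values of $\chi$ and $K^2$. Finally, $S$ is minimal and irregular with
$K_S^2>0$, hence of general type.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Put $\sigma:=y-8x\geq1$ and $\delta:=9x-y\geq10$. The fifteen rows represent
all classes in $\mathbb Z/5\times\mathbb Z/3$. So one of them has
$\sigma_0\equiv\sigma \pmod 5$ and $\delta_0\equiv\delta\pmod 3$. In every
row $\sigma_0\leq5$ and $\delta_0\leq12$. Therefore
$\sigma-\sigma_0\geq-4$ and $\delta-\delta_0\geq-2$, and the congruences
force both differences to be nonnegative. Theorem \ref{all} now gives a
surface with $\chi=x$ and $K^2=y$.
\end{proof}

The rows with $\delta_0\leq9$ also give surfaces on some of the nine
remaining lines. Recall that every admissible pair with $K^2\leq8\chi$
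occurs by \cite{persson} and \cite{xiao}, and that every admissible pair
with $K^2=9\chi$ occurs by \cite{CS}. Combining this with Theorem \ref{all},
we get

\begin{cor}\label{rest}
Suppose that an admissible pair $(\chi,K^2)$ is not realized by a minimal
surface of general type, and let $\delta=9\chi-K^2$. Then $\chi>\delta$, and
one of the following holds, with congruences taken modulo $5$:

\begin{itemize}
\item $\delta\in\{1,2,4,5\}$;
\item $\delta\in\{3,7\}$ and $\chi\not\equiv3$;
\item $\delta=6$ and $\chi\equiv0,3,4$;
\item $\delta=8$ and $\chi\equiv0,1,2$;
\item $\delta=9$ and $\chi\equiv2$.
\end{itemize}
\end{cor}

We do not know whether such a pair exists.

\begin{thebibliography}{BHPV}

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven,
{\em Compact complex surfaces}, second edition, Springer, Berlin, 2004.

\bibitem[CS]{CS} D. Cartwright, T. Steger, {\em Enumeration of the 50 fake
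projective planes}, C. R. Math. Acad. Sci. Paris 348 (2010), 11--13.

\bibitem[CD]{CD} F. Catanese, M. Dettweiler, {\em Vector bundles on curves
coming from variation of Hodge structures}, Internat. J. Math. 27 (2016),
arXiv:1505.05064.

\bibitem[Ch1]{chen1} Z. Chen, {\em On the geography of surfaces. Simply
connected minimal surfaces with positive index}, Math. Ann. 277 (1987),
141--164.

\bibitem[Ch2]{chen2} Z. Chen, {\em The existence of algebraic surfaces with
preassigned Chern numbers}, Math. Z. 206 (1991), 241--254.

\bibitem[EEK]{EEK} A. Edmonds, J. Ewing, R. Kulkarni, {\em Torsion free
subgroups of Fuchsian groups and tessellations of surfaces}, Invent. Math.
69 (1982), 331--346.

\bibitem[Fu]{fulton} W. Fulton, {\em Introduction to toric varieties},
Princeton University Press, 1993.

\bibitem[Hi]{hirz} F. Hirzebruch, {\em Arrangements of lines and algebraic
surfaces}, in: Arithmetic and geometry II, Progr. Math. 36, Birkh\"auser,
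1983, 113--140.

\bibitem[Is]{ishida} M.-N. Ishida, {\em The irregularities of Hirzebruch's
examples of surfaces of general type with $c_1^2=3c_2$}, Math. Ann. 262
(1983), 407--420.

\bibitem[Pe]{persson} U. Persson, {\em Chern invariants of surfaces of
general type}, Compositio Math. 43 (1981), 3--58.

\bibitem[RU]{RU} X. Roulleau, G. Urz\'ua, {\em Chern slopes of simply
connected complex surfaces of general type are dense in $[2,3]$}, Ann. of
Math. 182 (2015), 287--306.

\bibitem[So]{sommese} A. J. Sommese, {\em On the density of ratios of Chern
numbers of algebraic surfaces}, Math. Ann. 268 (1984), 207--221.

\bibitem[Ta]{tan} S.-L. Tan, {\em On the invariants of base changes of
pencils of curves, I}, Manuscripta Math. 84 (1994), 225--244.

\bibitem[Xi]{xiao} G. Xiao, {\em Surfaces fibr\'ees en courbes de genre
deux}, Lecture Notes in Math. 1137, Springer, Berlin, 1985.

\end{thebibliography}

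\end{document}
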